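\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[theorem]{}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathcal C}
\newcommand{\Sc}{\mathcal S}
\newcommand{\W}{\mathcal W}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\lra}{\longrightarrow}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cy}[1]{\langle #1\rangle}

\begin{document}

\title[Mutually dominating polyhedra]{Mutually dominating polyhedra need not be homotopy equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}

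\begin{abstract}
We construct infinitely many compact polyhedra of dimension three such that each one homotopy dominates all the others and no two are homotopy equivalent. This answers a question posed by Borsuk in 1967. We also construct an infinite, strictly decreasing chain of dominations between compact three-dimensional polyhedra, so that there are polyhedra of infinite depth. The fundamental groups are metabelian and linear, and for such groups three is the least dimension in which such families exist. The examples are minimal models, in a Cartan-Eilenberg category, of explicit modules defined by cyclotomic polynomials. As an application, we obtain two quasi-homeomorphic polyhedra of different homotopy types.
\end{abstract}

\maketitle
\tableofcontents

In his monograph \cite{B1}, K. Borsuk proposed comparing spaces by means of maps which have a right inverse. In the homotopy version of this programme, a space $Y$ \emph{dominates} a space $X$, written $X\le Y$, if there are maps $i:X\lra Y$ and $r:Y\lra X$ with $ri\simeq\id_X$. The map $r$ is called a \emph{domination}. Borsuk asked whether the implication
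$$
X\le Y\ \text{ and }\ Y\le X\quad\Longrightarrow\quad X\simeq Y \eqno{(0.1)}
$$
holds for compact absolute neighbourhood retracts, and in particular for compact polyhedra. It would hold if every domination of such a space over itself were a homotopy equivalence. He also asked for a weaker statement, namely whether quasi-homeomorphic absolute neighbourhood retracts have the same homotopy type (see \cite{B2}, and \cite{K4} for a discussion of these questions).

Write $X<Y$ if $X\le Y$ holds and $Y\le X$ does not. Later, in \cite{B3}, Borsuk defined the \emph{depth} of a compactum, which for a polyhedron is the supremum of the lengths of the strict chains below it. This led to the problem of whether every compact polyhedron has finite depth and, in particular, whether there can be an infinite chain of compact polyhedra
$$
Y_0>Y_1>Y_2>\cdots. \eqno{(0.2)}
$$

The known results point in the positive direction. I. Berstein and T. Ganea proved that a domination of a closed manifold over itself is a homotopy equivalence (\cite{BG}). The closest work to ours is that of D. Ko{\l}odziejczyk. She showed that a polyhedron can dominate infinitely many homotopy types (\cite{K1}), but that for polyhedra with virtually polycyclic fundamental group the implication $(0.1)$ holds and the depth is finite (\cite{K2}, \cite{K3}). She also proved $(0.1)$ for large classes of two-dimensional polyhedra (\cite{K4}). To our knowledge the general questions have remained open.

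Here we show that $(0.1)$ fails, and that a chain $(0.2)$ exists, already in dimension three (Theorems \ref{mutual} and \ref{depth}). The fundamental groups are groups of affine transformations of the rational line. In dimension two neither phenomenon occurs among complexes with a given Hopfian fundamental group (Corollary \ref{two}). We also answer the question on quasi-homeomorphisms in the negative (Theorem \ref{quasi}).

Our passage from modules to complexes can be phrased in the framework axiomatised by F. Guill\'en, V. Navarro, P. Pascual and A. Roig in \cite{GNPR}. Given strong and weak equivalences $\Sc\subset\W$ in a category $\C$, they single out cofibrant objects by a lifting property in $\C[\Sc^{-1}]$, and prove that morphisms between these objects can be computed in $\C[\W^{-1}]$. For minimal cofibrant objects this brings isomorphisms and retractions all the way back from $\C[\W^{-1}]$ to $\C$. We apply it to a category of complexes with fundamental group $G$, whose weak localisation consists of modules. Each $\Z G$-module with a finite free resolution of length one has a minimal model, which is a finite complex of dimension at most three, and direct summands give dominations.

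It remains to find the modules. Suppose that $a\in G$ is conjugate to both $a^2$ and $a^3$, put $\cy f=\Z G/\Z G f(a)$, and let $\Phi_d$ be the $d$-th cyclotomic polynomial. The basic computation is
$$
M\cong M\oplus\cy{\Phi_6},\qquad\text{where } M=\cy{\Phi_1}^2\oplus\cy{\Phi_2}\oplus\cy{\Phi_3}. \eqno{(0.3)}
$$
Over a subgroup of index four, $\cy{\Phi_6}$ breaks into four pieces, and a trace shows that a single piece is no longer absorbed. A variant, in which one splitting is available away from $2$ and another away from $3$, gives the chain $(0.2)$.

Several ingredients have precedents. Playing two primes against each other is the classical source of non-unique decompositions, both for lattices (\cite{R}) and for spaces (\cite{HR}). Over the rationals, conjugating a subgroup onto one of finite index produces the proper isometries of the Bost-Connes algebra (\cite{BC}). Our trace is a rank in the sense of Hattori and Stallings (\cite{Ha}, \cite{St}), built from a homogeneous distribution of the kind found in Tate's thesis (\cite{T}).

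\section{Minimal models of modules}

In this section we attach finite complexes to certain modules, in such a way that isomorphisms yield homotopy equivalences and direct summands yield dominations. Modules are left modules unless otherwise stated.

\subsection{Retracts of minimal objects}

\begin{para}\label{recall}
Let $\C$ be a category with classes $\Sc\subset\W$ of strong and weak equivalences, both closed under composition and containing the isomorphisms. We use the following notions from \cite{GNPR}. An object $X$ is \emph{cofibrant} if the functor $\C[\Sc^{-1}](X,-)$ takes weak equivalences to bijections. It is \emph{minimal} if, moreover, each weak equivalence $X\lra X$ is an isomorphism of $\C$. If every object receives a weak equivalence from a cofibrant one, then $(\C,\Sc,\W)$ is a \emph{left Cartan-Eilenberg category}. The class $\W$ is \emph{saturated} if it contains every morphism which is invertible in $\C[\W^{-1}]$.

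By \cite{GNPR}, Theorem 2.2.3, the map
$$
\C[\Sc^{-1}](X,Y)\lra\C[\W^{-1}](X,Y)
$$
is bijective whenever $X$ is cofibrant.
\end{para}

\begin{lemma}\label{retracts}
Suppose that $\W$ is saturated and that $\C\lra\C[\Sc^{-1}]$ is full. Let $X$ and $Y$ be minimal objects. If $X$ is a retract of $Y$ (resp. is isomorphic to $Y$) in $\C[\W^{-1}]$, then the same is true in $\C$.
\end{lemma}

\begin{proof}
By \ref{recall} and fullness, the given morphisms come from morphisms $i:X\lra Y$ and $r:Y\lra X$ of $\C$. Since $\W$ is saturated, $ri\in\W$, hence $ri$ is an automorphism of $X$. So $(ri)^{-1}r$ is a left inverse of $i$. In the second case $ir$ is an automorphism too, and $i$ is invertible.
\end{proof}

\subsection{A Cartan-Eilenberg category of complexes}

\begin{para}
Fix a finite connected CW complex $K$ of dimension two, with a base vertex, and put $G=\pi_1K$. Let $\C_K$ be the following category. An object is a CW complex $X$ which contains $K$ as a subcomplex, has the same $1$-skeleton as $K$, and is such that $\pi_1K\lra\pi_1X$ is bijective. A morphism is a homotopy class, relative to $K$, of maps which are the identity on $K$.

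Write $f\sim g$ if the restrictions of $f,g:X\lra Y$ to the $2$-skeleton $X^2$ are homotopic relative to $K$. This is a relative form of Fox's $2$-homotopy (\cite{F}), and it is a congruence by cellular approximation. Let $\Sc$ be the class of morphisms which are invertible in $\C_K/\!\sim$, and let $\W$ be the class of those which induce an isomorphism on $\pi_2$. Then $\Sc\subset\W$, and $\W$ is saturated.
\end{para}

The next result is a relative version of the theory of Mac Lane and Whitehead (\cite{MW}), in the language of \ref{recall}.

\begin{proposition}\label{CE}
With the notation above,
\begin{enumerate}[(1)]
\item $\C_K[\Sc^{-1}]=\C_K/\!\sim$;
\item if $\dim X\le3$, then $\pi_2$ identifies $\C_K[\Sc^{-1}](X,Y)$ with the set of $\Z G$-linear maps $\pi_2X\lra\pi_2Y$ which commute with the maps from $\pi_2K$; and
\item objects of dimension at most three are cofibrant, and $(\C_K,\Sc,\W)$ is a left Cartan-Eilenberg category.
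\end{enumerate}
\end{proposition}

\begin{proof}
(1) Consider the double $X\cup_{X^2}X$, with its inclusions $i_0,i_1$ and its fold map $p$. We have $pi_0=pi_1=\id$ and $i_0p\sim\id$. So $p\in\Sc$, and $i_0=i_1$ in $\C_K[\Sc^{-1}]$. If $f\sim g$, by homotopy extension we can choose representatives which agree on $X^2$. Then $f=hi_0$ and $g=hi_1$ for some $h$, so $f=g$ in $\C_K[\Sc^{-1}]$. Thus the quotient has the universal property of the localisation (cf. \cite{GNPR}, 1.3.3 and 1.3.4).

(2) The $2$-cells of $X$ outside $K$ are attached along loops which are null-homotopic in $K$. Hence $X^2\simeq K\vee\bigvee S^2$ relative to $K$, and $\pi_2X^2$ is the direct sum of $\pi_2K$ and the free module on the spheres. So relative homotopy classes of maps $X^2\lra Y$ correspond to linear maps $\pi_2X^2\lra\pi_2Y$ which extend the given map on $\pi_2K$. Such a map extends to $X$ if and only if it kills the attaching classes of the $3$-cells, that is, if and only if the linear map factors through $\pi_2X$.

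(3) The first assertion follows from (2). For the second, the inclusion of the $3$-skeleton of any object is a weak equivalence.
\end{proof}

\subsection{Finite minimal models}

\begin{definition}
A $\Z G$-module $M$ is \emph{admissible} if there is an exact sequence
$$
0\lra\Z G^q\stackrel{\partial}{\lra}\Z G^p\lra M\lra0
$$
with $p$ and $q$ finite. Given such a sequence, let $X(M)$ be the complex obtained from $K\vee\bigvee^pS^2$ by attaching $q$ cells of dimension three, along the images under $\partial$ of the basis elements in
$$
\Z G^p\subset\pi_2K\oplus\Z G^p=\pi_2\Big(K\vee\bigvee\nolimits^pS^2\Big).
$$
\end{definition}

Thus $X(M)$ is a finite complex, and $\pi_2X(M)=\pi_2K\oplus M$. Like every finite complex of dimension at most three, it has the homotopy type of a compact polyhedron of dimension at most three.

\begin{theorem}\label{models}
Let $M$ and $M'$ be admissible modules, with chosen resolutions. Then,
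\begin{enumerate}[(1)]
\item $X(M)$ is a minimal object of $\C_K$;
\item if $M\cong M'$, then $X(M)\simeq X(M')$; and
\item if $M$ is isomorphic to a direct summand of $M'$, then $X(M)\le X(M')$.
\end{enumerate}
\end{theorem}

\begin{proof}
The complex $X=X(M)$ is cofibrant by Proposition \ref{CE}. Since $\partial$ is injective, the homology of the pair of universal covers $(\widetilde X,\widetilde K)$ is concentrated in degree two, where it equals $\pi_2X/\pi_2K$. A weak equivalence $w:X\lra X$ induces an automorphism of this quotient, and it is the identity on $K$. Hence it induces isomorphisms on $\pi_1$ and on $H_*(\widetilde X)$. By Whitehead's theorem $w$ is a homotopy equivalence, and it is one relative to $K$ because $K\subset X$ is a cofibration. This proves (1).

By Proposition \ref{CE}(2), an isomorphism (resp. a retraction) between $M$ and $M'$, extended by the identity of $\pi_2K$, gives an isomorphism (resp. a retraction) between the complexes in $\C_K[\Sc^{-1}]$, and so in $\C_K[\W^{-1}]$. Now (2) and (3) follow from Lemma \ref{retracts}.
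\end{proof}

Finite direct sums of admissible modules are admissible. We will also need complements.

\begin{lemma}\label{complement}
If $M'$ and $M\oplus M'$ are admissible, then so is $M$.
\end{lemma}

\begin{proof}
The module $M$ is finitely generated, so there is an exact sequence $0\to J\to\Z G^t\to M\to0$. Add to it a resolution of $M'$, and compare the result with a resolution of $M\oplus M'$. By Schanuel's lemma, $J\oplus\Z G^s$ is free of finite rank for some $s$. Then $0\to J\oplus\Z G^s\to\Z G^{t+s}\to M\to0$ is the required resolution.
\end{proof}

\section{Modules over affine groups}

In this section we introduce the groups and modules used in the examples, and we prove a converse of Theorem \ref{models} for them.

\subsection{The groups $G(m,n)$}

\begin{para}
Let $m,n\ge2$ be multiplicatively independent integers. Let $A=\Z[1/mn]$, let $\Lambda\subset\Q^\times$ be the subgroup generated by $m$ and $n$, and put
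$$
G=G(m,n)=A\rtimes\Lambda.
$$
We write $a^b$ for the element given by $b\in A$, with $a=a^1$, and $u_\lambda$ for the element given by $\lambda\in\Lambda$. Thus $u_\lambda a^bu_\lambda^{-1}=a^{\lambda b}$. The group ring $\Z A\subset\Z G$ is a commutative domain.

The group $G$ has the presentation
$$
\langle\, a,u_m,u_n\mid u_mu_n=u_nu_m,\ \ u_mau_m^{-1}=a^m,\ \ u_nau_n^{-1}=a^n\,\rangle.
$$
Indeed, in the group so presented, the cyclic subgroups generated by $(u_mu_n)^{-k}a(u_mu_n)^k$, $k\ge0$, form an increasing sequence. Their union is normal and maps isomorphically onto $A$, and the quotient is $\Z^2\cong\Lambda$. From now on $K$ is the complex of this presentation.

The group $G$ is torsion-free and metabelian. As a finitely generated subgroup of $GL_2(\Q)$ it is residually finite, and therefore \emph{Hopfian}: its surjective endomorphisms are automorphisms.
\end{para}

\begin{para}\label{auto}
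The commutator subgroup of $G$ lies between $(m-1)A$ and $A$, and $G/A$ is torsion-free. So $A$ is the set of elements which have a positive power in the commutator subgroup, and it is characteristic. Hence, for each automorphism $\theta$ of $G$, there is a unit $c(\theta)$ of the ring $A$ such that
$$
\theta(a^b)=a^{c(\theta)b},\qquad b\in A.
$$
If $M$ is a module, $\theta_*M$ denotes the same abelian group with $g$ acting as $\theta^{-1}(g)$.
\end{para}

\begin{proposition}\label{converse}
Let $M$ and $M'$ be admissible $\Z G$-modules which are torsion over $\Z A$. If $X(M)\le X(M')$, then $\theta_*M$ is isomorphic to a direct summand of $M'$, for some automorphism $\theta$ of $G$. If $X(M)\simeq X(M')$, then $\theta_*M\cong M'$ for some $\theta$.
\end{proposition}

\begin{proof}
Let $i:X(M)\lra X(M')$ and $r:X(M')\lra X(M)$ satisfy $ri\simeq\id$. We may take both maps pointed. Then $ri$ is a pointed homotopy equivalence and, composing $r$ with its inverse, we may assume that $ri\simeq\id$ as pointed maps. Since $G$ is Hopfian, $\pi_1(r)$ is an automorphism, with inverse $\theta=\pi_1(i)$. Therefore $i$ and $r$ exhibit $\theta_*\pi_2X(M)$ as a direct summand of $\pi_2X(M')$. If $i$ is a homotopy equivalence, these two modules are isomorphic.

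The module $\pi_2K$ is contained in the free module $C_2(\widetilde K)$, so it is torsion-free over $\Z A$. Since $\theta(A)=A$, the $\Z A$-torsion submodules of $\theta_*\pi_2X(M)$ and $\pi_2X(M')$ are $\theta_*M$ and $M'$. Linear maps preserve them, and the result follows.
\end{proof}

\subsection{Cyclic modules}

\begin{para}\label{cyclic}
For a non-zero polynomial $f\in\Z[x]$, put
$$
\cy f=\Z G/\Z G f(a)=\Z G\otimes_{\Z[a^{\pm1}]}\Z[a^{\pm1}]/(f(a)).
$$
As $\Z G$ is a free right $\Z[a^{\pm1}]$-module, right multiplication by $f(a)$ is injective, so $\cy f$ is admissible. The decomposition $\Z G=\bigoplus_\lambda\Z A\,u_\lambda$ gives an isomorphism of $\Z A$-modules
\begin{equation}\label{restriction}
\cy f\cong\bigoplus_{\lambda\in\Lambda}\Z A/(f(a^\lambda)).
\end{equation}
In particular $\cy f$ is torsion over $\Z A$. For an automorphism $\theta$ of $G$ we have
\begin{equation}\label{twist}
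\theta_*\cy f\cong\Z G/\Z G f(a^{c(\theta)}).
\end{equation}
\end{para}

\begin{lemma}\label{rules}
Let $f,g,h\in\Z[x]$ be non-zero polynomials.
\begin{enumerate}[(1)]
\item If $\lambda\in\Lambda$ is an integer, then $\cy{f(x^\lambda)}\cong\cy f$.
\item If $(f,g)=\Z[x]$, then $\cy{hf}\oplus\cy{hg}\cong\cy h\oplus\cy{hfg}$. In particular, $\cy f\oplus\cy g\cong\cy{fg}$.
\item If an integer $t$ belongs to the ideal $(h,f)$, then multiplication by $t$ on $\cy h$ factors through $\cy{hf}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Right multiplication by $u_\lambda^{-1}$ carries $\Z G f(a)$ onto $\Z G f(a^\lambda)$.

(2) If $\alpha f+\beta g=1$, then
$$
\begin{pmatrix}\alpha&\beta\\-g&f\end{pmatrix}
\begin{pmatrix}hf&0\\0&hg\end{pmatrix}
\begin{pmatrix}1&-\beta g\\1&\alpha f\end{pmatrix}
=\begin{pmatrix}h&0\\0&hfg\end{pmatrix},
$$
and the two outer factors have determinant one. So the two diagonal matrices have isomorphic cokernels over $\Z[a^{\pm1}]$, and we extend scalars to $\Z G$.

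(3) Write $t=\alpha h+\beta f$. Multiplication by $f$ and multiplication by $\beta$ define maps $\Z[x]/(h)\to\Z[x]/(hf)\to\Z[x]/(h)$ whose composite is multiplication by $t$. Again we extend scalars.
\end{proof}

\subsection{Characters}\label{characters}
The invariants used below are defined in terms of the ring
$$
\Omega=\prod_{\ell\mid mn}\Q_\ell,
$$
where $\ell$ runs over the prime divisors of $mn$. It contains $A$ diagonally. Let $v_\ell(\omega)$ be the valuation of the component $\omega_\ell$ of $\omega\in\Omega$, and let $\{\omega_\ell\}\in\Z[1/\ell]/\Z$ be its fractional part. The formula
$$
\psi(\omega)=\exp\Big(2\pi\sqrt{-1}\,\sum_\ell\{\omega_\ell\}\Big)
$$
defines a character of the additive group of $\Omega$, whose kernel is the compact open subgroup $O=\prod_\ell\Z_\ell$. The value $\psi(\omega)$ is a root of unity of order
\begin{equation}\label{order}
\prod_\ell\ell^{\,\max(0,-v_\ell(\omega))}.
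\end{equation}

\section{Polyhedra which dominate each other}

In this section we prove that the implication $(0.1)$ fails. We use the group $G(2,3)$ and its subgroup $G(4,9)$. For both of them $A=\Z[1/6]$ and $\Omega=\Q_2\times\Q_3$.

\subsection{An absorbing module}

\begin{proposition}\label{absorb}
Over $G(2,3)$, the module $M=\cy{\Phi_1}^2\oplus\cy{\Phi_2}\oplus\cy{\Phi_3}$ satisfies $M\cong M\oplus\cy{\Phi_6}$.
\end{proposition}

\begin{proof}
We have $\Phi_1=x-1$, $\Phi_2=x+1$, $\Phi_3=x^2+x+1$ and $\Phi_6=x^2-x+1$. Hence
$$
\Phi_3-x\Phi_2=1,\qquad\Phi_6-x\Phi_1=1,
$$
and
\begin{gather*}
\Phi_1(x^2)=\Phi_1\Phi_2,\qquad\Phi_1(x^3)=\Phi_1\Phi_3,\qquad\Phi_1(x^6)=\Phi_1\Phi_2\Phi_3\Phi_6,\\
\Phi_2(x^3)=\Phi_6\Phi_2,\qquad\Phi_3(x^2)=\Phi_6\Phi_3.
\end{gather*}
Therefore
\begin{align*}
M&\cong\cy{\Phi_1\Phi_2}\oplus\cy{\Phi_1\Phi_3}\oplus\cy{\Phi_6\Phi_2}\oplus\cy{\Phi_6\Phi_3}\\
&\cong\cy{\Phi_1}\oplus\cy{\Phi_1\Phi_2\Phi_3}\oplus\cy{\Phi_6}\oplus\cy{\Phi_6\Phi_2\Phi_3}\\
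&\cong\cy{\Phi_1}\oplus\cy{\Phi_6}\oplus\cy{\Phi_2\Phi_3}\oplus\cy{\Phi_1\Phi_2\Phi_3\Phi_6}\\
&\cong\cy{\Phi_1}\oplus\cy{\Phi_6}\oplus\cy{\Phi_2}\oplus\cy{\Phi_3}\oplus\cy{\Phi_1}.
\end{align*}
The first line uses Lemma \ref{rules}(1). The second uses Lemma \ref{rules}(2) twice, with $f=\Phi_2$ and $g=\Phi_3$. The third uses it with $f=\Phi_1$, $g=\Phi_6$ and $h=\Phi_2\Phi_3$. The last line uses it with $h=1$, together with Lemma \ref{rules}(1) for $\lambda=6$.
\end{proof}

\begin{para}\label{defN}
For the rest of this section $G=G(4,9)$, and the symbols $\cy f$ refer to this group. Its cosets in $G(2,3)$ are represented by the elements $u_d$ with $d\mid6$. Since $u_df(a)=f(a^d)u_d$, the cyclic module of $G(2,3)$ defined by $f$ restricts to the $\Z G$-module $\bigoplus_{d\mid6}\cy{f(x^d)}$. So the restriction of $M$ is
$$
N=\bigoplus_{d\mid6}\Big(\cy{\Phi_1(x^d)}^2\oplus\cy{\Phi_2(x^d)}\oplus\cy{\Phi_3(x^d)}\Big).
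$$
Putting $S_d=\cy{\Phi_6(x^d)}$, Proposition \ref{absorb} gives
\begin{equation}\label{four}
N\cong N\oplus S_1\oplus S_2\oplus S_3\oplus S_6.
\end{equation}
For $k\ge0$ we define $N_k=N\oplus S_1^{\,k}$.
\end{para}

\subsection{A trace}
By \eqref{four}, an additive invariant with finite non-negative values cannot distinguish the modules $N_k$. We construct one which takes values of both signs.

\begin{para}
Let $C^\infty(\Omega)$ be the algebra of locally constant complex functions on $\Omega$, and let $C_c^\infty(\Omega)$ be the ideal of those with compact support. A unit $c\in A^\times$ acts on both by $(c\cdot\phi)(\omega)=\phi(c\omega)$. Put
$$
\sigma(c)=(-1)^{v_2(c)+v_3(c)}.
$$

For $\phi\in C_c^\infty(\Q_\ell)$ and $i\in\Z$, let $\phi_i$ be the mean value of $\phi$ on $\ell^i\Z_\ell^\times$ with respect to Haar measure. It is zero for $i\ll0$ and equals $\phi(0)$ for $i\gg0$. So
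$$
\mu_\ell(\phi)=\sum_{i\in\Z}(-1)^i(\phi_i-\phi_{i-1})
$$
is a finite sum. It equals $1$ on the characteristic function of $\Z_\ell$. Since $(c\cdot\phi)_i=\phi_{i+v_\ell(c)}$, we have $\mu_\ell(c\cdot\phi)=(-1)^{v_\ell(c)}\mu_\ell(\phi)$. Hence the linear form $\mu=\mu_2\otimes\mu_3$ on $C_c^\infty(\Omega)=C_c^\infty(\Q_2)\otimes C_c^\infty(\Q_3)$ satisfies
\begin{equation}\label{homogeneous}
\mu(\mathbf 1_O)=1,\qquad\mu(c\cdot\phi)=\sigma(c)\mu(\phi).
\end{equation}
In particular, $\mu$ is invariant under $\Lambda$, which is generated by $4$ and $9$.
\end{para}

\begin{para}
Consider the crossed product and its two-sided ideal
$$
\B=\bigoplus_{\lambda\in\Lambda}C^\infty(\Omega)u_\lambda,\qquad
\I=\bigoplus_{\lambda\in\Lambda}C_c^\infty(\Omega)u_\lambda,
$$
where $u_\lambda\phi=(\lambda\cdot\phi)u_\lambda$. Define $\tau:\I\lra\mathbb C$ by applying $\mu$ to the coefficient of $u_1$. Then
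$$
\tau(yz)=\tau(zy),\qquad y,z\in\I.
$$
It suffices to check this for $y=\phi u_\lambda$ and $z=\phi'u_{\lambda'}$. Both sides vanish unless $\lambda\lambda'=1$. In that case they are $\mu(\phi\,(\lambda\cdot\phi'))$ and $\mu((\lambda^{-1}\cdot\phi)\,\phi')$, which agree by the invariance of $\mu$.
\end{para}

\begin{lemma}\label{rank}
Let $e_1,\dots,e_p$ and $e'_1,\dots,e'_q$ be idempotents of $C_c^\infty(\Omega)$. If the $\B$-modules $\bigoplus_i\B e_i$ and $\bigoplus_j\B e'_j$ are isomorphic, then $\sum_i\mu(e_i)=\sum_j\mu(e'_j)$.
\end{lemma}

\begin{proof}
An isomorphism and its inverse are given by right multiplication by matrices with entries $y_{ij}\in e_i\B e'_j$ and $z_{ji}\in e'_j\B e_i$. These entries lie in $\I$, and they satisfy $\sum_jy_{ij}z_{ji}=e_i$ and $\sum_iz_{ji}y_{ij}=e'_j$. Therefore
$$
\sum_i\mu(e_i)=\sum_{i,j}\tau(y_{ij}z_{ji})=\sum_{i,j}\tau(z_{ji}y_{ij})=\sum_j\mu(e'_j),
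$$
as required.
\end{proof}

\begin{proposition}\label{distinct}
If $\theta_*N_j\cong N_k$ for some automorphism $\theta$ of $G$, then $j=k$.
\end{proposition}

\begin{proof}
There is a ring homomorphism $\Z G\lra\B$ which sends $u_\lambda$ to $u_\lambda$ and $a^b$ to the function $\omega\mapsto\psi(b\omega)$. For a non-zero polynomial $f$, let $e_f$ be the characteristic function of the set
$$
\{\omega\in\Omega\ ;\ f(\psi(\omega))=0\}.
$$
This set is a finite union of cosets of $O$, so $e_f\in C_c^\infty(\Omega)$. For $c\in A^\times$, the image of $f(a^c)$ in $\B$ is a locally constant function which vanishes exactly on the support of $c\cdot e_f$. It is therefore the product of $1-c\cdot e_f$ and a unit of $C^\infty(\Omega)$, and
$$
\B\otimes_{\Z G}\big(\Z G/\Z G f(a^c)\big)\cong\B\,(c\cdot e_f).
$$
By Lemma \ref{rank}, the number $\sum_i\mu(c_i\cdot e_{f_i})$ depends only on the isomorphism class of the module $E=\bigoplus_i\Z G/\Z G f_i(a^{c_i})$. Denote it by $\mu(E)$. It is additive, and by \eqref{twist} and \eqref{homogeneous} we have
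$$
\mu(\theta_*N_j)=\sigma(c(\theta))\,\mu(N_j)=\pm\mu(N_j).
$$

Let us compute $\mu(N_k)$. For $d\mid6$ we have $e_{f(x^d)}=d\cdot e_f$. Since $\sum_{d\mid6}\sigma(d)=0$, it follows that $\mu(N)=0$. On the other hand $e_{x-1}=\mathbf 1_O$, and
$$
e_{\Phi_6}=e_{x^6-1}-e_{x^3-1}-e_{x^2-1}+e_{x-1}.
$$
So $\mu(S_1)=\sigma(6)-\sigma(3)-\sigma(2)+\sigma(1)=4$, and $\mu(N_k)=4k$. Thus $\theta_*N_j\cong N_k$ implies $\pm4j=4k$, that is, $j=k$.
\end{proof}

\subsection{The examples}

\begin{theorem}\label{mutual}
There are compact connected polyhedra $X_0,X_1,X_2,\dots$ of dimension three, with fundamental group $G(4,9)$, such that
\begin{enumerate}[(1)]
\item $X_j\le X_k$ for all $j$ and $k$; and
\item $X_j$ and $X_k$ are not homotopy equivalent if $j\ne k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X_k$ be a three-dimensional polyhedron homotopy equivalent to $X(N_k)$. Iterating \eqref{four} we obtain
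$$
N\cong N_j\oplus(S_2\oplus S_3\oplus S_6)^j.
$$
So $N_j$ is isomorphic to a direct summand of $N$, and hence of $N_k$. Now (1) follows from Theorem \ref{models}(3). Assertion (2) follows from Propositions \ref{converse} and \ref{distinct}.
\end{proof}

\begin{corollary}
There is a domination $X_0\lra X_0$ which is not a homotopy equivalence.
\end{corollary}

\begin{proof}
Take dominations $r:X_0\lra X_1$ and $r':X_1\lra X_0$. Then $r'r$ is a domination. If it were a homotopy equivalence, $r$ would have homotopy inverses on both sides, which contradicts Theorem \ref{mutual}(2).
\end{proof}

\begin{remark}
For compact polyhedra, shape morphisms are the same as homotopy classes of maps. So Theorem \ref{mutual} also shows that two fundamental absolute neighbourhood retracts (see \cite{B2}) can shape dominate each other without having the same shape.
\end{remark}

\section{A polyhedron of infinite depth}

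In this section we construct the chain $(0.2)$. Here $G=G(10,15)$, so that
$$
A=\Z[1/30],\qquad\Lambda=\{2^i3^j5^{i+j}\ ;\ i,j\in\Z\},\qquad\Omega=\Q_2\times\Q_3\times\Q_5.
$$

\subsection{Splitting at two primes}

\begin{theorem}\label{depth}
There are compact connected polyhedra $Y_F$ of dimension three, with fundamental group $G(10,15)$, indexed by the finite sets $F$ of positive integers, such that
$$
Y_{F'}\le Y_F\quad\Longleftrightarrow\quad F\subset F'.
$$
In particular $Y_\emptyset>Y_{\{1\}}>Y_{\{1,2\}}>\cdots$, and $Y_\emptyset$ has infinite depth.
\end{theorem}

The polyhedra are defined in \ref{defY}, where one implication is proved. The other one is Proposition \ref{strict}.

\begin{para}\label{cyclotomic}
We use three standard facts on cyclotomic polynomials.
\begin{enumerate}[(i)]
\item If every prime divisor of $t$ divides $d$, then $\Phi_d(x^t)=\Phi_{dt}(x)$.
\item If the prime $\ell$ does not divide $d$, then $\Phi_d(x^{\ell^k})=\prod_{j=0}^k\Phi_{d\ell^j}(x)$.
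\item In characteristic $p$, the roots of $\Phi_d$ are the roots of unity whose order is the largest divisor of $d$ prime to $p$. So $\Phi_d$ and $\Phi_{d'}$ have no common root there unless $d/d'$ is an integral power of $p$.
\end{enumerate}
For $k\ge0$ put $d_k=30\cdot5^k$, and define
$$
P_k=\cy{\Phi_{d_k}},\qquad L=\cy{\Phi_{10}}\oplus\cy{\Phi_{15}}.
$$
\end{para}

\begin{lemma}\label{split}
For each $k\ge1$ there are linear maps $\iota_k:P_k\lra L$ and $\rho_k:L\lra P_k$ such that $\rho_k\iota_k=\id$.
\end{lemma}

\begin{proof}
By \ref{cyclotomic}(i) and (ii),
$$
\Phi_{10}(x^{15^k})=\prod_{j=0}^k\Phi_{10\cdot3^j5^k}(x),\qquad
\Phi_{15}(x^{10^k})=\prod_{j=0}^k\Phi_{15\cdot2^j5^k}(x).
$$
In both products the factor with $j=1$ is $h=\Phi_{d_k}$. Write them as $hf$ and $hg$. By Lemma \ref{rules}(1), $\cy{hf}\cong\cy{\Phi_{10}}$ and $\cy{hg}\cong\cy{\Phi_{15}}$.

By \ref{cyclotomic}(iii), the monic polynomials $h$ and $f$ have no common root in any characteristic other than $3$. So their resultant, which lies in the ideal $(h,f)$, is $\pm3^s$ for some $s$. In the same way $(h,g)$ contains a power $2^t$. By Lemma \ref{rules}(3) there are maps
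$$
P_k\stackrel{i}{\lra}\cy{\Phi_{10}}\stackrel{r}{\lra}P_k,\qquad
P_k\stackrel{i'}{\lra}\cy{\Phi_{15}}\stackrel{r'}{\lra}P_k
$$
with $ri=3^s$ and $r'i'=2^t$. Choose integers $\alpha,\beta$ with $3^s\alpha+2^t\beta=1$, and put $\iota_k=(i,i')$ and $\rho_k(y,z)=\alpha r(y)+\beta r'(z)$.
\end{proof}

\begin{lemma}\label{orthogonal}
If $j\ne k$, every linear map $P_k\lra P_j$ is zero.
\end{lemma}

\begin{proof}
It is enough to see that $\Phi_{d_k}(a)$ acts injectively on $P_j$. By \eqref{restriction}, we may consider one summand $\Z A/(\Phi_{d_j}(a^\lambda))$. Write $\lambda=s/t$ in lowest terms and put $y=a^{1/t}$. The prime divisors of $s$ and $t$ divide $30$, so
$$
\Phi_{d_j}(a^\lambda)=\Phi_{sd_j}(y),\qquad\Phi_{d_k}(a)=\Phi_{td_k}(y).
$$
As $\Z A$ is free over $\Z[y^{\pm1}]$, the summand is a direct sum of copies of the domain $\Z[y^{\pm1}]/(\Phi_{sd_j}(y))$. The element $\Phi_{td_k}(y)$ is non-zero in this domain unless $sd_j=td_k$, which means that $\lambda=5^{k-j}$. But the only power of $5$ in $\Lambda$ is $1$.
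\end{proof}

\begin{para}\label{defY}
By the two lemmas, the endomorphisms $\iota_k\rho_k$, $k\ge1$, are pairwise orthogonal idempotents of $L$. For a finite set $F$ of positive integers, put $L_F=\bigcap_{k\in F}\ker\rho_k$, with $L_\emptyset=L$. If $F\subset F'$, then
\begin{equation}\label{decomposition}
L_F\cong L_{F'}\oplus\bigoplus_{k\in F'\setminus F}P_k.
\end{equation}
In particular $L\cong L_F\oplus\bigoplus_{k\in F}P_k$. So $L_F$ is torsion over $\Z A$, and it is admissible by Lemma \ref{complement}. We define
$$
E_F=P_0^{\,3}\oplus L_F,
$$
and we let $Y_F$ be a three-dimensional polyhedron homotopy equivalent to $X(E_F)$. The summand $P_0^{\,3}$ will serve to control the automorphisms of $G$. By \eqref{decomposition} and Theorem \ref{models}(3), $F\subset F'$ implies $Y_{F'}\le Y_F$.
\end{para}

\subsection{Multiplicities}

\begin{para}
Let $\omega\in\Omega$ have non-zero components. Let $V_\omega$ be the complex vector space with basis $(w_\lambda)_{\lambda\in\Lambda}$, made into a right $\Z G$-module by
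$$
w_\lambda a^b=\psi(b\lambda\omega)w_\lambda,\qquad w_\lambda u_{\lambda'}=w_{\lambda\lambda'}.
$$
For a module $E$ put $m_\omega(E)=\dim_{\mathbb C}(V_\omega\otimes_{\Z G}E)$. This is additive on direct sums. For $c\in A^\times$, the element $f(a^c)$ acts diagonally on $V_\omega$, so
\begin{equation}\label{count}
m_\omega\big(\Z G/\Z G f(a^c)\big)=\#\{\lambda\in\Lambda\ ;\ f(\psi(\lambda c\omega))=0\}=m_{c\omega}(\cy f).
\end{equation}
Define the \emph{level} of $\omega$ by
$$
\kappa(\omega)=v_2(\omega)+v_3(\omega)-v_5(\omega)+1.
$$
Every integer occurs as a level.
\end{para}

\begin{lemma}\label{multiplicity}
For every automorphism $\theta$ of $G$ we have $m_\omega(\theta_*E_F)=\nu_F\big(\kappa(c(\theta)\omega)\big)$, where
$$
\nu_F(k)=\begin{cases}
0&\text{if }k<0,\\
3&\text{if }k=0,\\
1&\text{if }k\in F,\\
2&\text{otherwise.}
\end{cases}
$$
\end{lemma}

\begin{proof}
Put $\omega'=c(\theta)\omega$ and $\kappa=\kappa(\omega')$. As $\lambda$ runs over $\Lambda$, the vector $(v_2,v_3,v_5)$ of valuations of $\lambda\omega'$ runs exactly once over the integer solutions of
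$$
v_2+v_3-v_5+1=\kappa.
$$
By \eqref{order}, $\psi(\lambda\omega')$ has order $d_k$ precisely when this vector is $(-1,-1,-k-1)$. So, by \eqref{twist} and \eqref{count}, $m_\omega(\theta_*P_k)$ is $1$ if $\kappa=k$, and $0$ otherwise.

Likewise, the order is $10$ precisely when the vector is $(-1,v,-1)$ with $v\ge0$, and it is $15$ precisely when the vector is $(v,-1,-1)$ with $v\ge0$. In both cases $v=\kappa-1$. So $m_\omega(\theta_*L)$ is $2$ if $\kappa\ge1$, and $0$ otherwise.

All these numbers are finite, and the formula follows from the isomorphism $E_F\oplus\bigoplus_{k\in F}P_k\cong P_0^{\,3}\oplus L$.
\end{proof}

\begin{proposition}\label{strict}
If $Y_{F'}\le Y_F$, then $F\subset F'$.
\end{proposition}

\begin{proof}
By Proposition \ref{converse}, some $\theta_*E_{F'}$ is isomorphic to a direct summand of $E_F$. Put $c=c(\theta)$ and $t=v_2(c)+v_3(c)-v_5(c)$, so that $\kappa(c\omega)=\kappa(\omega)+t$. By Lemma \ref{multiplicity},
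$$
\nu_{F'}(k+t)\le\nu_F(k),\qquad k\in\Z.
$$
Taking $k=-t$ we find $\nu_F(-t)\ge3$, hence $t=0$. Then $\nu_{F'}(k)\le1$ for every $k\in F$, which means that $F\subset F'$.
\end{proof}

This completes the proof of Theorem \ref{depth}.

\section{Quasi-homeomorphisms and two-dimensional polyhedra}

In this section we deduce from Theorem \ref{mutual} the answer to Borsuk's question on quasi-homeomorphisms. We then explain what prevents our examples from having dimension two.

\subsection{Quasi-homeomorphic polyhedra}

\begin{para}
Given compact metric spaces $U$ and $V$, write $U\rightsquigarrow V$ if for each $\varepsilon>0$ there is a continuous surjection $U\lra V$ whose fibres have diameter less than $\varepsilon$. This does not depend on the metrics. The spaces are \emph{quasi-homeomorphic} if $U\rightsquigarrow V$ and $V\rightsquigarrow U$.

A continuous surjection between compacta is \emph{monotone} if its fibres are connected. Under such a map preimages of connected sets are connected. In particular, composites of monotone maps are monotone.
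\end{para}

\begin{lemma}\label{onto}
Let $V$ be a compact polyhedron, and let $U\subset V$ be a compact manifold of positive dimension, possibly with boundary. If there is a monotone retraction $r:V\lra U$, then $U\rightsquigarrow V$.
\end{lemma}

\begin{proof}
Triangulate $V$ so finely that, for each simplex $\Delta_j$, the set $r(\Delta_j)$ lies in a connected open set $U_j\subset U$ of diameter less than $\varepsilon/3$. Choose pairwise disjoint closed coordinate balls $B_j\subset U_j$ in the interior of $U$. The open set $r^{-1}(U_j)$ is connected, hence path connected, and it contains $B_j$ and $\Delta_j$. So it contains a path $\gamma_j$ which starts at the centre of $B_j$ and passes through every point of $\Delta_j$.

Define $g:U\lra V$ to be the inclusion outside the balls. Identifying $B_j$ with the unit ball, let $g$ stretch the shell $1/2\le|z|\le1$ radially onto $B_j$, and put $g(z)=\gamma_j(1-2|z|)$ for $|z|\le1/2$. Then $g$ is continuous and onto, and $rg$ moves each point less than $\varepsilon/3$. Hence the fibres of $g$ have diameter at most $2\varepsilon/3$.
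\end{proof}

\begin{para}\label{thick}
For a compact polyhedron $Q$ and a sufficiently large integer $D$, let $R_D(Q)$ be a regular neighbourhood of a piecewise linear copy of $Q$ in $\R^D$. We use the following classical fact (\cite{Wh}, \cite{Wa}): if $Q$ and $Q'$ are simple homotopy equivalent, then $R_D(Q)$ and $R_D(Q')$ are homeomorphic for all large $D$, whatever the embeddings. We refer to \cite{RS} for regular neighbourhoods and collapses.
\end{para}

\begin{lemma}\label{neighbourhoods}
Let $Q\subset Q'$ be a pair of compact polyhedra which admits a monotone retraction $Q'\lra Q$. Then $R_D(Q)\rightsquigarrow R_D(Q')$ for all large $D$.
\end{lemma}

\begin{proof}
Embed $Q'$ in $\R^{D-1}$, and replace it by the graph of a non-negative piecewise linear function which vanishes exactly on $Q$. Then $Q'$ lies in $\R^{D-1}\times[0,\infty)$ and meets the boundary of this half-space in $Q$. Put $U=R_{D-1}(Q)\times[-1,0]$. This manifold is homeomorphic to $R_D(Q)$, and it collapses to $Q=U\cap Q'$.

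Let $V$ be a regular neighbourhood of $U\cup Q'$ in $\R^D$. It collapses to $U\cup Q'$, and so to $Q'$. Hence it is a regular neighbourhood of $Q'$. An elementary collapse is realised by a retraction whose fibres are points or segments, so there is a monotone retraction $V\lra U\cup Q'$. The given retraction, together with the identity of $U$, defines a monotone retraction $U\cup Q'\lra U$. Now apply Lemma \ref{onto} to the composite.
\end{proof}

\begin{theorem}\label{quasi}
For all large $D$, the compact polyhedra $R_D(X_0)$ and $R_D(X_1)$ are quasi-homeomorphic, but not homotopy equivalent.
\end{theorem}

\begin{proof}
The second assertion follows from Theorem \ref{mutual}(2), so we prove the first.

Let $\Sigma$ be the suspension of the join of the discrete sets $\Z/2$ and $\Z/3$. It is simply connected, and its reduced homology is $\widetilde H_0(\Z/2)\otimes\widetilde H_0(\Z/3)$, in degree two. Adding $1$ in both sets defines a simplicial automorphism of $\Sigma$. It fixes the suspension points, and it makes $H_2(\Sigma)$ into the module $\Z[x]/(\Phi_6)$. Let $T$ be its mapping torus, and let $C\subset T$ be the circle traced by one suspension point. The bundle projection is a monotone retraction $T\lra C$. A generator of the module $\pi_2T$ gives a map
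$$
(C\vee S^2)\cup_{\Phi_6}e^3\lra T.
$$
It induces isomorphisms on $\pi_1$ and on the homology of the universal covers, so it is a homotopy equivalence relative to $C$. Therefore, if $E$ is admissible, gluing $T$ to $X(E)$ along a loop which represents $a^d$ produces the homotopy type of $X(E\oplus S_d)$.

Let $Q_0\simeq X_0$ be a compact polyhedron in which $a,a^2,a^3,a^6$ are represented by disjoint embedded circles, for instance a regular neighbourhood of high dimension. Obtain $Q_1$ by gluing a copy of $T$ along the first circle, and obtain $Q_2\supset Q_1$ by gluing three more copies along the other circles. There are monotone retractions $Q_2\lra Q_1\lra Q_0$. Moreover $Q_1\simeq X_1$ and, by \eqref{four} and Theorem \ref{models}(2), $Q_2\simeq X_0$.

The Whitehead group of a torsion-free solvable group vanishes, as a consequence of the Farrell-Jones conjecture for these groups, proved in \cite{We}. So all these homotopy equivalences are simple. By \ref{thick} and Lemma \ref{neighbourhoods},
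$$
R_D(X_0)\cong R_D(Q_0)\rightsquigarrow R_D(Q_1)\cong R_D(X_1)
$$
and
$$
R_D(X_1)\cong R_D(Q_1)\rightsquigarrow R_D(Q_2)\cong R_D(X_0),
$$
which proves the theorem.
\end{proof}

\subsection{Two-dimensional polyhedra}
The next proposition is a standard application of a theorem of Kaplansky (\cite{Ka}): for any group $G$, an isomorphism $J\oplus\Z G^p\cong\Z G^p$ forces $J=0$. Results of this kind appear in \cite{K4}. We include the proof in order to delimit our examples.

\begin{proposition}\label{euler}
Let $r:Y\lra X$ be a domination between finite connected complexes of dimension at most two, which induces an isomorphism of fundamental groups. Then $\chi(X)\le\chi(Y)$, and if equality holds, $r$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
Let $G$ be the fundamental group and let $i$ be a cellular homotopy section of $r$. Let $C_*$ be the mapping cone of $C_*(\widetilde X)\lra C_*(\widetilde Y)$. It is a complex of finitely generated free modules, concentrated in degrees $0$ to $3$. Its only homology is $J=\operatorname{coker}\pi_2(i)$, in degree two.

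Since $i$ has a left homotopy inverse, $C_*$ is a homotopy retract of $C_*(\widetilde Y)$. So its third cohomology vanishes with any coefficients, and $C_3\lra C_2$ is a split monomorphism. It follows that $J\oplus\Z G^p\cong\Z G^q$ for some $p,q$ with $q-p=\chi(Y)-\chi(X)$. Taking coinvariants we see that $q\ge p$. If $q=p$, then $J=0$ by Kaplansky's theorem, so $i$ and $r$ are homotopy equivalences.
\end{proof}

\begin{corollary}\label{two}
Among the finite connected complexes of dimension at most two with a given Hopfian fundamental group, the implication $(0.1)$ holds and there is no chain $(0.2)$.
\end{corollary}

\begin{proof}
Every domination between such complexes induces an isomorphism on $\pi_1$, so Proposition \ref{euler} applies. This gives $(0.1)$. It also shows that the Euler characteristic decreases strictly along a chain $(0.2)$. But it is bounded below by $1-b_1$, where $b_1$ is the first Betti number of the group.
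\end{proof}

\begin{remark}
Thus the dimension in Theorems \ref{mutual} and \ref{depth} is optimal for Hopfian groups. We do not know whether $(0.1)$ holds for all two-dimensional polyhedra. By Proposition \ref{euler}, the fundamental group of a counterexample would be isomorphic to a proper retract of itself.
\end{remark}

\begin{thebibliography}{GNPR}

\bibitem[BG]{BG} I. Berstein, T. Ganea, \emph{Remark on spaces dominated by manifolds}, Fund. Math. 47 (1959).

\bibitem[B1]{B1} K. Borsuk, \emph{Theory of Retracts}, Monografie Matematyczne 44, PWN, Warsaw, 1967.

\bibitem[B2]{B2} K. Borsuk, \emph{Theory of Shape}, Monografie Matematyczne 59, PWN, Warsaw, 1975.

\bibitem[B3]{B3} K. Borsuk, \emph{Some problems in the theory of shape of compacta}, Russian Math. Surveys 34:6 (1979).

\bibitem[BC]{BC} J.-B. Bost, A. Connes, \emph{Hecke algebras, type III factors and phase transitions with spontaneous symmetry breaking in number theory}, Selecta Math. (N.S.) 1 (1995).

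\bibitem[F]{F} R. H. Fox, \emph{On the Lusternik-Schnirelmann category}, Ann. of Math. 42 (1941).

\bibitem[GNPR]{GNPR} F. Guill\'en, V. Navarro, P. Pascual, A. Roig, \emph{A Cartan-Eilenberg approach to homotopical algebra}, J. Pure Appl. Algebra 214 (2010).

\bibitem[Ha]{Ha} A. Hattori, \emph{Rank element of a projective module}, Nagoya Math. J. 25 (1965).

\bibitem[HR]{HR} P. Hilton, J. Roitberg, \emph{On principal $S^3$-bundles over spheres}, Ann. of Math. 90 (1969).

\bibitem[Ka]{Ka} I. Kaplansky, \emph{Fields and Rings}, University of Chicago Press, 1969.

\bibitem[K1]{K1} D. Ko{\l}odziejczyk, \emph{There exists a polyhedron dominating infinitely many different homotopy types}, Fund. Math. 151 (1996).

\bibitem[K2]{K2} D. Ko{\l}odziejczyk, \emph{Homotopy dominations by polyhedra with polycyclic-by-finite fundamental groups}, Topology Appl. 153 (2005).

\bibitem[K3]{K3} D. Ko{\l}odziejczyk, \emph{Polyhedra with virtually polycyclic fundamental groups have finite depth}, Fund. Math. 197 (2007).

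\bibitem[K4]{K4} D. Ko{\l}odziejczyk, \emph{Polyhedra for which every homotopy domination over itself is a homotopy equivalence}, Topology Appl. 207 (2016).

\bibitem[MW]{MW} S. Mac Lane, J. H. C. Whitehead, \emph{On the 3-type of a complex}, Proc. Nat. Acad. Sci. U.S.A. 36 (1950).

\bibitem[R]{R} I. Reiner, \emph{Failure of the Krull-Schmidt theorem for integral representations}, Michigan Math. J. 9 (1962).

\bibitem[RS]{RS} C. P. Rourke, B. J. Sanderson, \emph{Introduction to Piecewise-Linear Topology}, Springer, 1972.

\bibitem[St]{St} J. Stallings, \emph{Centerless groups: an algebraic formulation of Gottlieb's theorem}, Topology 4 (1965).

\bibitem[T]{T} J. Tate, \emph{Fourier analysis in number fields and Hecke's zeta-functions}, in Algebraic Number Theory (J. W. S. Cassels, A. Fr\"ohlich, eds.), Academic Press, 1967.

\bibitem[Wa]{Wa} C. T. C. Wall, \emph{Classification problems in differential topology IV. Thickenings}, Topology 5 (1966).

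\bibitem[We]{We} C. Wegner, \emph{The Farrell-Jones conjecture for virtually solvable groups}, J. Topol. 8 (2015).

\bibitem[Wh]{Wh} J. H. C. Whitehead, \emph{Simplicial spaces, nuclei and $m$-groups}, Proc. London Math. Soc. 45 (1939).

\end{thebibliography}

\end{document}
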